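\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}

\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\mE}{{\mathbb E}}
\newcommand{\mP}{{\mathbb P}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calD}{{\mathcal D}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[The Swendsen--Wang dynamics at low temperature]{Logarithmic mixing of the Swendsen--Wang dynamics for the Ising and Potts models below the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Swendsen--Wang dynamics on a $d$-dimensional box or torus with $N$ sites mixes in $\Theta(\log N)$ steps at every temperature below the critical one at which the random cluster measure is exponentially mixing. This covers the whole low temperature phase of the planar Potts model, the whole low temperature phase of the Ising model on the torus in every dimension, and every Potts model at sufficiently low temperature.
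\end{abstract}

\maketitle

Given a finite graph, an integer $q\geq 2$ and $\beta>0$, the Potts measure gives to each coloring of the vertices with $q$ colors a weight $e^{-\beta}$ for every edge whose ends have different colors. The case $q=2$ is the Ising model. Swendsen and Wang \cite{SW} proposed to sample this measure by repeating two operations: open each monochromatic edge with probability $p=1-e^{-\beta}$, then give an independent uniform color to each open cluster. Since large clusters change color at once, this chain is expected to be fast even in the ordered phase, where single spin dynamics are slow.

We consider the ordered phase $\beta>\beta_c(q,d)$ in dimension $d\geq2$. The graph has $N=n^d$ sites and is a torus, a box with free boundary, or a box with monochromatic boundary.

Our purpose is to determine the order of the mixing time. For planar boxes Blanca, Caputo, Parisi, Sinclair and Vigoda \cite{BCPSV} proved the bound $O(N\log N)$, and they singled out as an important open problem the bound $O(\log N)$ for all $\beta>\beta_c$. In general dimension Gheissari and Sinclair \cite{GS} obtained $O(N^2\log N)$ under a spatial mixing condition on the random cluster measure, and predicted that the true order is $\log N$. Under the same condition we prove, for $\beta>\beta_c$, that
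$$
c\log N\leq t_{\rm mix}\leq C\log N,
$$
and that the spectral gap is bounded away from zero (Theorems \ref{teo:upper} and \ref{teo:lower}). The condition is known for all $\beta>\beta_c$ if $d=2$, so the problem of \cite{BCPSV} is settled. It is also known for all $\beta>\beta_c$ for the Ising model on the torus in any dimension, and for all $q$ and $d$ if $\beta$ is large.

We now describe the proof. It starts from the perfect simulation algorithm of De Santis and Maffei \cite{DM}. They mark in advance each update of an edge as black, white or gray, so that only gray updates look at the configuration. They then observe that a region whose boundary is held together by open edges cannot see the connections outside it. In this way a nonlocal dynamics becomes a local function of its marks. The argument does not apply directly here. The Swendsen--Wang dynamics is not monotone, its recoloring couples distant edges, and from a bad initial state an interface can cut every boundary around a given point.

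We therefore use both ideas in terms of entropy. In Section \ref{sec:crossing} we show that the influence of the outside on a ball is controlled by the number of clusters, beyond the first, which cross a surrounding annulus. It follows that in one step the free energy of a ball decreases by a dissipation term, up to a flux proportional to this number (Proposition \ref{prp:balance}). Next we represent an \emph{arbitrary} law $\nu$ as the output of a process driven by black, white and gray marks. These marks are not independent, but their relative entropy with respect to independent marks is controlled by the dissipation of $\nu$. This bounds both the flux and the free energy by the dissipation (Lemma \ref{lem:count} and Proposition \ref{prp:main}), and gives local relaxation at a stretched exponential rate from every initial state (Theorem \ref{teo:local}). In Section \ref{sec:mixing} a quadratic recursion makes the rate exponential. The last section collects the consequences for the Ising and Potts models.

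We close with some references. Logarithmic mixing on the lattice was known at high temperature \cite{NS,BCPSV}. It was recently proved for the Ising model in a nonzero field on graphs of bounded degree \cite{CJMYZ}, and for random regular graphs in the uniqueness regime \cite{BGPZ}. In the ordered phase on the lattice, a sublinear bound was obtained by Martinelli \cite{Ma} for $q=2$ and very large $\beta$. The bound of \cite{GS} rests on Ullrich's comparison with the single bond dynamics \cite{Ul}. Several of our tools are borrowed. Lemma \ref{lem:settled} is the argument of Martinelli and Olivieri \cite{MO}, adapted to the random cluster model in \cite{HaS,GS}, and our final recursion has the same form as theirs. Good sites are in the spirit of Pisztora \cite{Pi}. The balance between dissipation and boundary flux goes back to Holley and Stroock \cite{Ho,HSt}, and our dissipation is a local version of a term in the spin/edge factorization of \cite{BCPSV}. Lemma \ref{lem:count} is akin to the shattering--escape dichotomy of \cite{BGPZ}. The lower bound follows the strategy of Hayes and Sinclair \cite{HS}.

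\section{Some notation on lattices and entropy}

The \emph{sites} are the points of $\{0,\dots,n-1\}^d$. The graph $G$, with edge set $E$, is one of the following: the \emph{torus}, the \emph{free box}, or the \emph{wired box}. The last is obtained from the free box by identifying all boundary sites to one \emph{wired vertex}, so that edges between boundary sites become loops. Connections and clusters always refer to $G$. A \emph{lattice path} is a nearest neighbor path of sites, which makes no use of this identification.

Distances are taken in the supremum norm (periodically on the torus), and an edge is located at its midpoint. For a site or an edge $z$, we write $B(z,R)$ for the set of edges and $\Lambda(z,R)$ for the set of sites at distance at most $R$ from $z$. Throughout, $n$ is large and all radii are at most $n/10$. Two facts then hold because $d\geq 2$.
\begin{enumerate}[\indent (G1)]
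\item The edges outside $B(z,R)$ form a connected graph.
\item For a site $o$ and an integer $j\geq1$, the set $\Sigma(o,j)$ of sites at distance $j$ from $o$ is connected by lattice paths inside it. It contains a boundary site whenever $\Lambda(o,j)$ does.
\end{enumerate}
Indeed, the first set is a union of slabs and the second a union of faces. There is at least one for each direction, and those of different directions meet.

We write $H$ for Shannon entropy, $\KL$ for relative entropy and $\|\cdot\|$ for the total variation norm (half the $\ell^1$ norm). We use freely the chain rule, the data processing inequality, Pinsker's inequality, and the superadditivity of $\KL(\cdot\|Q)$ when $Q$ is a product measure. We also need two elementary bounds. For an event $\calE$, a random subset $M$ of a finite set $D$, and $r>0$,
\begin{align}
Q'(\calE)&\leq \KL(Q'\|Q)+2Q(\calE),\label{eq:event}\\
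H(M)&\leq r\,\mE|M|+|D|e^{-r}.\label{eq:subset}
\end{align}
The first is the variational inequality for $\KL$ applied to $1_\calE$. The second follows by comparing the law of $M$ with the law proportional to $e^{-r|M|}$.

The letters $C,c$ denote positive constants which may change from line to line. They depend only on $d,q,p$ and on the constants in \eqref{SM} below.

\section{The random cluster measure and the mixing condition}

A configuration is a set $\omega\subset E$ of open edges, which we identify with its indicator function. Its restriction to $A\subset E$ is $\omega_A$, and $A^c=E\setminus A$. Let $\kappa(\omega)$ be the number of clusters, including isolated vertices. The random cluster measure is
$$
\pi(\omega)\propto p^{|\omega|}(1-p)^{|E\setminus\omega|}q^{\kappa(\omega)}.
$$
Its standard properties can be found in \cite{Gr}. Changing one edge changes $\pi(\omega)$ by a bounded factor (finite energy). Let $\pi^1_B$ and $\pi^0_B$ be $\pi$ conditioned on all edges of $B^c$ being open, respectively closed. On $B$, the conditional law given any $\omega_{B^c}$ lies stochastically between these two. We write $p_c=p_c(q,d)$ for the critical point on $\mZ^d$, and define $\beta_c$ by $p_c=1-e^{-\beta_c}$.

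Fix one of the three families of graphs. Our mixing condition is that, for all large $n$, all $e\in E$ and $1\leq r\leq n/10$,
\begin{equation}\label{SM}\tag{SM}
\pi^1_{B(e,r)}(e\in\omega)-\pi^0_{B(e,r)}(e\in\omega)\leq Ce^{-cr}.
\end{equation}
For the torus this is weak spatial mixing on $\mZ^d$. For a box it is what \cite{GS} calls strong spatial mixing for the given boundary condition. \emph{Until Section \ref{sec:appl} we assume \eqref{SM} and $p_c<p<1$.}

By monotone coupling and a union bound, \eqref{SM} has the following consequence. If $|h|\leq1$ and $h$ depends only on the edges of a set $F$, then
\begin{equation}\label{eq:mix}
\big|\pi[\,h\mid \text{edges at distance}>r\text{ from }F\,]-\pi[h]\big|\leq C|F|e^{-cr}.
\end{equation}
For a ball $B$ away from the boundary, $\pi_B^0$ and $\pi_B^1$ are the free and wired measures of $\mZ^d$ on $B$. Hence \eqref{eq:mix} also holds for the free infinite volume measure $\phi$. For the same reason $|\pi[h]-\phi[h]|\leq C|F|e^{-cr}$ if $F=B(x,R)$ and $B(x,R+r)$ does not touch the boundary.

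\section{Construction of the cluster dynamics}

\subsection{The Swendsen--Wang dynamics}
A \emph{random coloring} $\sigma$ of $\omega$ gives independent uniform colors in $\mZ/q\mZ$ to its clusters. If $\omega$ has law $\nu$, we denote the law of $(\omega,\sigma)$ by $\hat\nu$. Then $\mu=\hat\pi$ is the Edwards--Sokal measure \cite{ES}. Under $\mu$, given $\sigma$, the monochromatic edges are open independently with probability $p$ and the others are closed.

For $F\subset E$, let $R_F$ be the kernel on pairs which keeps $\sigma$ and $\omega_{F^c}$ and resamples $\omega_F$ from this conditional law. Thus $R_F=\prod_{e\in F}R_{\{e\}}$. Let $P_F$ be the kernel on configurations which draws a random coloring, applies $R_F$ and forgets the colors. It preserves $\pi$. The Swendsen--Wang dynamics on edges is $P=P_E$. Since $Ph=\mu[\mu[h\mid\sigma]\mid\omega]$, it is self-adjoint and positive semidefinite on $L^2(\pi)$.

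Orient the edges and set $\tau_F=(\sigma_x-\sigma_y)_{xy\in F}$. The resampling of $F$ uses $\sigma$ only through $\tau_F$. Given $\omega$, the map $\sigma\mapsto\tau_F$ is a group homomorphism, whose kernel consists of the colorings constant on the clusters of $\omega\cup F$. Therefore $\tau_F$ is uniform on a group $\calT_F(\omega)$ which decreases as $\omega$ increases, and
\begin{equation}\label{eq:group}
|\calT_F(\omega)|=q^{\kappa(\omega)-\kappa(\omega\cup F)}.
\end{equation}

\subsection{Marks}\label{ssec:marks}
Let $\chi_e(\omega)$ be $1$ if the ends of $e$ are connected in $\omega$, and $0$ otherwise. A \emph{mark} is a pair $(u,v)\in\{0,1\}^2$. To \emph{update} $e$ with this mark is to replace $\omega_e$ by
\begin{equation}\label{eq:rule}
u\cdot\max\{v,\chi_e(\omega)\}.
\end{equation}
In the language of \cite{DM}, the mark is white if $u=0$, black if $u=v=1$, and gray otherwise. Under the \emph{product law} all the variables $u$ and $v$ are independent, with $u\sim\Ber(p)$ and $v\sim\Ber(1/q)$. The update is then the kernel $P_{\{e\}}$. It preserves $\pi$, and also $\pi_B^0$ and $\pi_B^1$ if $e\in B$. The rule \eqref{eq:rule} is increasing in $\omega$.

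Fix an order on $E$. A \emph{sweep} updates all the edges in this order, each with a new mark. Given $e$ and the marks of $r$ sweeps, the \emph{upper} and \emph{lower chains} of $e$ start from $E$ and from $\varnothing$, and perform only the updates in $B(e,r)$. We call $e$ \emph{$r$-settled} if the two chains end with the same value at $e$. This depends only on the marks in $B(e,r)$. Induction over the updates gives the following property.

\medskip\noindent
\emph{Sandwich property.} Consider a process whose edges in $B(e,r)$ change only through the updates of these $r$ sweeps. Suppose that in each such update $\chi$ is evaluated at some configuration that agrees with the current one on $B(e,r)$. Then the process stays between the two chains, whatever its initial state and its behavior outside $B(e,r)$. In particular, if $e$ is $r$-settled, all such processes end with the same value at $e$.

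\section{Crossing clusters}\label{sec:crossing}

This section is deterministic. We first show that an annulus crossed by at most one cluster hides the outside from the inside, and that each further crossing cluster costs a bounded factor. Then we bound the number of these further clusters by a count of local defects.

Let $o$ be a site, let $R,w\geq1$ be integers, and set $A=B(o,R)$ and $B=B(o,R+w)$. A \emph{crossing cluster} of $\omega$ is a cluster of $\omega\cap(B\setminus A)$ which is incident both to an edge of $A$ and to an edge of $B^c$. Set
$$
k(\omega)=k_{A,B}(\omega)=\max\{0,\text{number of crossing clusters}-1\}.
$$

\begin{lemma}\label{lem:rank}
For $\alpha\subset A$, $\eta\subset B\setminus A$ and $\gamma\subset B^c$, the integer
$$
I(\alpha,\gamma)=\kappa(\eta)-\kappa(\eta\cup\alpha)-\kappa(\eta\cup\gamma)+\kappa(\eta\cup\alpha\cup\gamma)
$$
satisfies $0\leq I(\alpha,\gamma)\leq k(\eta)$. Moreover, if $\omega$ and $\omega'$ agree on $B$, then
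\begin{equation}\label{eq:spec}
\pi(\omega_A\mid\omega_{A^c})\leq q^{2k(\omega)}\,\pi(\omega'_A\mid\omega'_{A^c}),
\end{equation}
and for every value $\tau$ of $\tau_{B^c}$,
\begin{equation}\label{eq:tau}
\mu(\tau\mid\omega)\leq q^{k(\omega)}\,\mu(\tau\mid\omega\setminus A).
\end{equation}
Here $\omega\setminus A$ is the full configuration obtained by closing the edges of $A$.
\end{lemma}

\begin{proof}
Take the real vector space with a basis indexed by the clusters of $\eta$. Associate to each edge the difference of the basis vectors of its two ends. A set $F$ of edges spans a subspace of dimension $\kappa(\eta)-\kappa(\eta\cup F)$. So $I(\alpha,\gamma)$ is the dimension of the intersection of the spans of $\alpha$ and $\gamma$. A vector in this intersection is supported on the crossing clusters and has coordinate sum zero. This proves the first claim.

The probability of $\alpha$ given $(\eta,\gamma)$ is proportional to its probability given $(\eta,\varnothing)$ times $q^{I(\alpha,\gamma)}$. The two probabilities thus differ by a factor at most $q^{k(\eta)}$, which gives \eqref{eq:spec}.

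Finally let $\omega=\alpha\cup\eta\cup\gamma$. By \eqref{eq:group}, the index of $\calT_{B^c}(\omega)$ in $\calT_{B^c}(\omega\setminus A)$ is $q^{I(\alpha,B^c)-I(\alpha,\gamma)}\leq q^{k(\eta)}$. This gives \eqref{eq:tau}.
\end{proof}

Let $\eps\in(0,1/20)$ be a constant, to be fixed in Lemma \ref{lem:rare}, and let $r\geq1/\eps$ be an integer.

An edge $e$ is \emph{$r$-exposed} in $\omega$ if $\chi_e(\omega\cap B(e,r))\neq\chi_e(\omega\cup B(e,r)^c)$. If $e$ is not exposed, then $\chi_e$ takes the same value on all configurations that agree with $\omega$ on $B(e,r)$. By (G1) we also have
\begin{equation}\label{eq:private}
\parbox{0.8\textwidth}{if $e$ is not $r$-exposed and $\chi_e(\omega)=0$, then the cluster of one of the ends of $e$ is incident only to edges of $B(e,r)$.}
\end{equation}

A site $y$ is \emph{$r$-long} if an open lattice path, possibly of length zero, joins it to a site at distance $r$ from $y$ or, in the wired box, to a boundary site. A site $x$ is \emph{$r$-good} if
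\begin{enumerate}[\indent (a)]
\item $\Lambda(x,\eps r)$ contains an $r$-long site, and
\item all $r$-long sites of $\Lambda(x,3\eps r)$ are connected in $\omega\cap B(x,r)$.
\end{enumerate}
If two good sites $x,x'$ are at distance at most $2\eps r$, then $\Lambda(x',\eps r)\subset\Lambda(x,3\eps r)$. Hence the two sets of long sites in (b) intersect.

We call $x$ \emph{$r$-defective} if it is not $r$-good or is an end of an $r$-exposed edge. This depends only on the edges of $B(x,2r)$.

\begin{lemma}\label{lem:crossing}
If $w\geq 8r$, then
$$
k_{A,B}(\omega)\leq \frac Cw\,\#\{x\in\Lambda(o,R+w/2): x\text{ is $r$-defective in }\omega\}.
$$
\end{lemma}

\begin{proof}
Let $\Sigma=\Sigma(o,j)$ with $R+w/4\leq j\leq R+w/2$. We claim that every crossing cluster $\calC$ contains a long site of $\Sigma$. If $\calC$ does not contain the wired vertex, it contains a lattice path from $\Lambda(o,R)$ to distance $R+w$ from $o$, and this path meets $\Sigma$ at a long site. Suppose that $\calC$ contains the wired vertex. If $\Sigma$ contains a boundary site, we take that site. If not, then by (G2) there is no boundary site in $\Lambda(o,j)$. So $\calC$ contains a lattice path from $\Lambda(o,R)$ to the boundary, and it meets $\Sigma$ at a long site.

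For $x\in\Sigma$ we have $B(x,r)\subset B\setminus A$. So if $x$ is good, the long sites of $\Lambda(x,3\eps r)$ lie in a single cluster of $\omega\cap(B\setminus A)$, and adjacent good sites give the same cluster. Suppose that $s$ sites of $\Sigma$ are not good. By (G2), the good ones form at most $1+2ds$ connected components. Hence there are at most $1+2ds+s$ crossing clusters, and $k\leq(2d+1)s$. Now average over $j$.
\end{proof}

\section{Coupling of single bond updates and rarity of defects}

From now on $r$ is an integer with $r_0\leq r\leq n/100$, where $r_0$ is a sufficiently large constant.

\begin{lemma}\label{lem:settled}
Under the product law, for every order on $E$, each edge fails to be $r$-settled with probability at most $e^{-\sqrt r}$.
\end{lemma}

\begin{proof}
Let $\theta(t)$ be the maximum over $e$ of the probability that $e$ is not $t$-settled. By the sandwich property $\theta$ is nonincreasing. Let $\ell\leq t$ and $B=B(e,\ell)$.

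Consider the four chains which perform only the updates in $B$ and start from $E$, $\pi^1_B$, $\pi_B^0$ and $\varnothing$. After a sweep in which all the marks in $B$ are white, the first two coincide, and so do the last two. By \eqref{SM},
\begin{equation}\label{eq:theta1}
\theta(t)\leq Ce^{-c\ell}+2\big(1-(1-p)^{C\ell^d}\big)^t.
\end{equation}

Next we prove
\begin{equation}\label{eq:theta2}
\theta(2t)\leq C\ell^d\,\theta(t)^2+Ce^{-c\ell}.
\end{equation}
Run the upper and lower chains of $e$ for $r=2t$. Let $\zeta$ be the state after $t$ sweeps of a chain that starts from $\pi$ and performs all updates with the same marks. With probability at most $|B|\theta(t)$, some edge of $B$ is not $t$-settled in the first $t$ sweeps. A final disagreement at $e$ also requires that $e$ is not $t$-settled in the last $t$ sweeps, which is an independent event. This gives the first term.

In the remaining case both chains agree with $\zeta$ on $B$ after $t$ sweeps. From then on they lie between the two chains that start from $\zeta\cap B$ and $\zeta\cup B^c$ and perform only the updates in $B$. Since $\zeta$ has law $\pi$, the first of these always dominates $\pi_B^0$ and the second is always dominated by $\pi_B^1$. So they disagree at $e$ with probability at most $Ce^{-c\ell}$, and \eqref{eq:theta2} follows.

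Let $x$ be small and $\ell=\lceil(2/c)\log(1/x)\rceil\leq t$. By \eqref{eq:theta2}, $\theta(t)\leq x$ implies $\theta(2t)\leq x^{3/2}$. By \eqref{eq:theta1} the iteration can start at a constant $t_0$, and the condition $\ell\leq t$ persists. Thus $\theta(2^jt_0)\leq x^{(3/2)^j}$. This suffices because $3/2>\sqrt2$.
\end{proof}

\begin{lemma}\label{lem:rare}
There are $\eps\in(0,1/20)$ and $a\in(0,1/2)$ such that every site is $r$-defective with $\pi$-probability at most $e^{-r^a}$.
\end{lemma}

\begin{proof}
\emph{Exposed edges.} Let $B=B(e,r)$. Invariance under \eqref{eq:rule} gives
$$
\pi^i_B(e\in\omega)=p/q+p(1-1/q)\,\pi_B^i[\chi_e],\qquad i=0,1.
$$
By stochastic domination and \eqref{SM},
\begin{equation}\label{eq:exposed}
\pi(e\text{ is $r$-exposed})\leq\pi_B^1[\chi_e]-\pi^0_B[\chi_e]\leq Ce^{-cr}.
\end{equation}

\emph{Condition (b).} Suppose that $y,z\in\Lambda(x,3\eps r)$ are long and not connected in $\omega\cap B(x,r)$. Fix a lattice path from $y$ to $z$ in $\Lambda(x,3\eps r)$ with at most $6d\eps r$ edges, and open its edges one at a time. Let $e$ be the edge whose opening first connects $y$ and $z$ in $B(x,r)$, and let $\omega'$ be the configuration just before. In $\omega'$ the ends of $e$ are not connected inside $B(e,\lfloor r/2\rfloor)\subset B(x,r)$. The cluster of each end contains $y$ or $z$, so it is incident to an edge outside $B(e,\lfloor r/2\rfloor)$. By \eqref{eq:private}, $e$ is $\lfloor r/2\rfloor$-exposed in $\omega'$. Sum over $y,z,e$ and use finite energy and \eqref{eq:exposed}. We find that (b) fails with probability at most $Cr^{2d+1}e^{C\eps r-cr}$, with $C,c$ independent of $\eps$. We fix $\eps$ so small that this is exponentially small in $r$.

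\emph{Condition (a).} We use the following remark. Let $L\leq r$, and let $x_0,\dots,x_m$ be $L$-good sites such that consecutive ones are at distance at most $2\eps L$ and $x_m$ is at distance at least $2r$ from $x_0$. Then $\Lambda(x_0,\eps L)$ is connected to $\Lambda(x_m,\eps L)$, and so it contains an $r$-long site.

Let $h(L)$ be the $\phi$-probability that the origin of $\mZ^d$ is not $L$-good. The bound on (b) passes to $\phi$ by the remark after \eqref{eq:mix}. Since $p>p_c$, there is almost surely an infinite cluster, and therefore $h(L)\to0$.

Fix an integer $\lambda\geq10/\eps$. Take two sequences of sites which start at $(0,\pm5L,0,\dots,0)$ and advance in the first direction by steps $\lceil\eps L\rceil$ over a distance $2\lambda L$. Each has at most $C$ sites. If (a) fails at the origin for $r=\lambda L$, then by the remark each sequence contains a site which is not $L$-good. By \eqref{eq:mix} and the bound on (b),
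$$
h(\lambda L)\leq Ch(L)^2+Ce^{-cL}.
$$
Hence $g(L)=(C+1)(h(L)+e^{-cL/2})$ satisfies $g(\lambda L)\leq g(L)^2$. For a large constant $L_0$ we get $h(\lambda^jL_0)\leq e^{-2^j}$ for all $j$.

Now let $x$ be a site of $G$, and take the largest $L=\lambda^jL_0\leq\eps r/20$. There is a straight lattice path of length $2r$ which starts within distance $5L$ of $x$ and stays at distance at least $5L$ from the boundary. Each of its sites fails to be $L$-good with $\pi$-probability at most $e^{-2^j}+Ce^{-cL}$. If all of them are $L$-good, then (a) holds at $x$. Since $2^j\geq cr^{\log2/\log\lambda}$, the lemma follows.
\end{proof}

In what follows we write $\varrho=e^{-r^a}$.

\section{The local free energy}

Let $\nu$ be any law on configurations, let $f=\nu/\pi=\hat\nu/\mu$, and let $A\subset E$. We define the \emph{free energy} and the \emph{dissipation} of $\nu$ in $A$ by
$$
\Gamma_A(\nu)=\mu\Big[f\log\frac f{\mu[f\mid\omega_{A^c}]}\Big],\qquad
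\Delta_A(\nu)=\mu\Big[f\log\frac f{\mu[f\mid\sigma,\omega_{A^c}]}\Big].
$$
They are the conditional relative entropies of $\omega_A$, under $\hat\nu$ with respect to $\mu$, given $\omega_{A^c}$ and given $(\sigma,\omega_{A^c})$ respectively. In particular, if $\omega$ has law $\nu$, then
\begin{equation}\label{eq:Gamma}
\Gamma_A(\nu)=-H(\omega_A\mid\omega_{A^c})-\mE\log\pi(\omega_A\mid\omega_{A^c}).
\end{equation}
By Jensen's inequality and finite energy, both quantities increase with $A$, and
$$
0\leq\Delta_A(\nu)\leq\Gamma_A(\nu)\leq C|A|.
$$

\subsection{The balance in one step}

\begin{prop}\label{prp:balance}
Let $A=B(o,R)$, $B=B(o,R+w)$, $F\supset B$ and $\nu'=\nu P_F$. Then
$$
\Gamma_A(\nu')\leq\Gamma_B(\nu)-\Delta_B(\nu)+3\log q\cdot\nu'[k_{A,B}].
$$
\end{prop}

\begin{proof}
Let $(\omega,\sigma)$ have law $\hat\nu$ and let $\omega'$ be the result of resampling $F$. Let $\omega''$ be equal to $\omega'$ on $B$ and to $\omega$ on $B^c$. The pair $(\omega'',\sigma)$ has density $\mu[f\mid\sigma,\omega_{B^c}]$ with respect to $\mu$. So its conditional relative entropy given $\omega''_{B^c}$ is exactly $\Gamma_B(\nu)-\Delta_B(\nu)$.

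This quantity can only decrease if we condition on $W=\omega''_{A^c}$ and retain only $\tau=\tau_{B^c}$ from $\sigma$. Thus
$$
\Gamma_B(\nu)-\Delta_B(\nu)\geq-H(\omega'_A,\tau\mid W)-\mE\log\pi(\omega''_A\mid\omega''_{A^c})-\mE\log\mu(\tau\mid\omega'').
$$
Since $\omega'$ and $\omega''$ agree on $B$, by \eqref{eq:spec} and \eqref{eq:tau} the right side is at least
\begin{align*}
&-H(\omega'_A\mid\tau,W)-\mE\log\pi(\omega'_A\mid\omega'_{A^c})-3\log q\cdot\mE\,k(\omega')\\
&\qquad+\big\{-H(\tau\mid W)-\mE\log\mu(\tau\mid\omega''\setminus A)\big\}.
\end{align*}
The configuration $\omega''\setminus A$ is a function of $W$. So the term in braces is a conditional relative entropy, and it is nonnegative. Moreover $\omega'_{A^c}$ is a function of $(\tau,W)$ and of the coins used on $F\setminus B$, which are independent of $(\omega'_A,\tau,W)$. Hence $H(\omega'_A\mid\tau,W)\leq H(\omega'_A\mid\omega'_{A^c})$, and we conclude by \eqref{eq:Gamma}.
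\end{proof}

\subsection{Marks for an arbitrary law}\label{ssec:process}

Partition $E$ into $m\leq Cr^d$ classes $S_1,\dots,S_m$ such that distinct edges of a class are at distance more than $8r$. Order $E$ class by class, extend $S_i$ periodically in $i$, and set $T=mr$. Updating $S_1,\dots,S_T$ amounts to $r$ sweeps.

Given $\nu$ and $D\subset E$, we construct configurations $X_0,\dots,X_T$ and marks $(u_{i,e},v_{i,e})$ for $e\in S_i\cap D$. Let $X_0$ have law $\nu$. At step $i$, write $S=S_i\cap D$ and do the following with fresh randomness.
\begin{enumerate}[\indent (1)]
\item Draw a random coloring $\sigma_i$ of $X_{i-1}$.
\item For $e\in S$ with $\chi_e(X_{i-1})=0$, let $v_{i,e}$ be the indicator that $e$ is monochromatic in $\sigma_i$. For the other $e\in S$, let $v_{i,e}$ be an independent $\Ber(1/q)$ variable.
\item Obtain $X_i$ by resampling $S$ from its conditional law \emph{under $\hat\nu$}, given $\sigma_i$ and the restriction of $X_{i-1}$ to $S^c$.
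\item For monochromatic $e\in S$, let $u_{i,e}=X_i(e)$. For the other $e\in S$, let $u_{i,e}$ be an independent $\Ber(p)$ variable.
\end{enumerate}
Every $X_i$ has law $\nu$, and
$$
X_i(e)=u_{i,e}\max\{v_{i,e},\chi_e(X_{i-1})\}\qquad\text{for }e\in S_i\cap D.
$$
A ball of radius $3r$ contains at most one edge of each class. In particular, the sandwich property applies to $X$ at every $e$ with $B(e,r)\subset D$.

Each single $v_{i,e}$ has law $\Ber(1/q)$ given all that precedes step $i$. Let $\calF_i$ be generated by all that precedes part (3) of step $i$. By the definition of the dissipation,
\begin{equation}\label{eq:u}
\mE\,\KL\big(\text{law of }(u_{i,e})_{e\in S}\text{ given }\calF_i\,\big\|\,\Ber(p)^{S}\big)=\Delta_S(\nu)\leq\Delta_D(\nu).
\end{equation}

\begin{lemma}\label{lem:count}
Let $D^\circ$ be the set of sites $x$ with $B(x,3r)\subset D$. Each of the following is at most $r^C(\Delta_D(\nu)+|D|\varrho)$:
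\begin{enumerate}[\indent (i)]
\item the expected number of edges with an end in $D^\circ$ which are not $r$-settled for the marks just constructed;
\item the expected number, under $\nu$, of $r$-defective sites in $D^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in D^\circ$. Give each $e\in B(x,2r)$ the final value at $e$ of its own lower chain. Let $\calE_x$ be the event that $x$ is defective in the resulting configuration, or that some edge of $B(x,2r)$ is not settled. This event depends only on the marks in $B(x,3r)$. Under the product law, compare with $r$ sweeps started from $\pi$. The sandwich property and Lemmas \ref{lem:settled} and \ref{lem:rare} show that $\calE_x$ then has probability at most $Cr^d\varrho$.

Let $h_{i,e}$ be the expected relative entropy of $u_{i,e}$ given $\calF_i$ with respect to $\Ber(p)$. By \eqref{eq:u} and superadditivity, $\sum_eh_{i,e}\leq\Delta_D(\nu)$ for each $i$.

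Reveal the marks in $B(x,3r)$ in order of time. There is at most one at each step, and its $v$-coordinate has exactly the conditional law $\Ber(1/q)$. By the chain rule and convexity, the relative entropy of these marks with respect to the product law is at most the sum of the corresponding $h_{i,e}$. So \eqref{eq:event} gives
$$
\mP(\calE_x)\leq\sum_{i=1}^T\ \sum_{e\in S_i\cap B(x,3r)}h_{i,e}+Cr^d\varrho .
$$
Summing over $x\in D^\circ$, we get $\sum_x\mP(\calE_x)\leq Cr^d(T\Delta_D(\nu)+|D|\varrho)$. This proves (i). If $x$ is defective in $X_T$, then $\calE_x$ occurs by the sandwich property. Since $X_T$ has law $\nu$, this proves (ii).
\end{proof}

\subsection{The dissipation controls the free energy}

In the next statement it is essential that the factor $r^K$ does not depend on $R$.

\begin{prop}\label{prp:main}
There is an integer $K$ such that, for every $\nu$ and for $A=B(o,R)$ and $B=B(o,R+r^K)$,
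$$
\Gamma_A(\nu)\leq r^K\big(\Delta_B(\nu)+|B|\varrho\big).
$$
\end{prop}

\begin{proof}
Let $\ell=10rT$ and $A_j=B(o,R+j\ell)$. We write $\Theta$ for any quantity bounded by $r^C(\Delta_{A_5}(\nu)+|A_5|\varrho)$. It is enough to show that $\Gamma_A(\nu)\leq\Theta$.

Construct the process $X$ with $D=A_4$. By Lemma \ref{lem:count}(i), the expected number of unsettled edges in $A_3$ is at most $\Theta$. By Lemma \ref{lem:count}(ii) applied to $A_5$, and by Lemma \ref{lem:crossing},
\begin{equation}\label{eq:few}
\nu\big[\#\{r\text{-exposed edges in }D\}\big]\leq\Theta,\qquad\nu[k_{A,A_1}]\leq\Theta.
\end{equation}

\medskip\noindent
\emph{Step 1: the marks are close to the product law.}
Let $\calD$ be the conditional relative entropy of all the marks given $X_0$, with respect to the product law. We show that $\calD\leq\Theta$.

Condition on all that precedes step $i$. For each $e\in S_i\cap D$ which is not exposed in $X_{i-1}$ and has $\chi_e(X_{i-1})=0$, choose a cluster as in \eqref{eq:private}. It contains exactly one end of $e$, and it is incident to no other edge of $S_i$. Condition further on the colors of all the clusters not chosen, and on the $v_{i,e}$ of the exposed edges. The remaining $v_{i,e}$ are then independent $\Ber(1/q)$ variables.

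So, given the past, the law of $(v_{i,e})_e$ has density at most $q^s$ with respect to the product law, where $s$ is the number of exposed edges in $S_i\cap D$. The chain rule, \eqref{eq:u} and \eqref{eq:few} now give $\calD\leq\Theta$.

\medskip\noindent
\emph{Step 2: a second process, started from equilibrium near $A$.}
Define deterministic sets by $Q_0=A_2$ and
$$
Q_i=Q_{i-1}\setminus\bigcup\big\{B(e,2r): e\in S_i,\ B(e,2r)\not\subset Q_{i-1}\big\}.
$$
The balls $B(e,2r)$ with $e\in S_i$ are disjoint. Hence each of them is either contained in $Q_i$ or disjoint from it. Each step reduces the inner radius by at most $4r$, so $Q_T\supset A_1$. Call the mark of $e$ at step $i$ \emph{inner} if $e\in Q_i$, and \emph{outer} otherwise. Let $O$ consist of $X_0$ and all the outer marks.

Let $Z_0$ have law $\pi$ and be independent of all the above. Obtain $Z_i$ from $Z_{i-1}$ by updating the edges of $S_i\cap Q_i$ one after another by \eqref{eq:rule}, with the inner marks.

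Let $Y_0$ be equal to $Z_0$ on $Q_0$ and to $X_0$ elsewhere. Set $Y_i=Z_i$ on $Q_i$, set
$$
Y_i(e)=u_{i,e}\max\big\{v_{i,e},\chi_e\big(Y_{i-1}\cap B(e,2r)\big)\big\}\qquad\text{for }e\in(S_i\cap D)\setminus Q_i,
$$
and set $Y_i=Y_{i-1}$ on the remaining edges. The outer updates of step $i$ read no edge of $Q_i$. On $Q_{i-1}\setminus Q_i$ we have $Y_{i-1}=Z_{i-1}=Z_T$. By induction on $i$,
\begin{equation}\label{eq:meas}
\text{$Y_T$ on $Q_T^c$ is a function of $O$ and of $Z_T$ on $Q_T^c$.}
\end{equation}

\medskip\noindent
\emph{Step 3: the two processes nearly agree.}
Let $M\subset D$ be the set where $X_T$ and $Y_T$ differ. We show that $\mE|M|\leq\Theta$.

At step $i$ the process $Y$ changes only on $S_i\cap D$. Each edge $e'$ of this set is updated with $\chi_{e'}$ evaluated at a configuration that agrees with $Y_{i-1}$ on $B(e',2r)$. If $e'\in B(e,r)$, then $B(e,r)\subset B(e',2r)$. So the sandwich property applies to $Y$ as well as to $X$, and every edge of $M\cap A_3$ is unsettled.

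For the other edges, observe that $X_i(e)\neq Y_i(e)$ forces one of two things. Either $X_{i-1}$ and $Y_{i-1}$ differ in $B(e,2r)$, or $e$ belongs to $D$ and is exposed in $X_{i-1}$. Now $X_0=Y_0$ outside $A_2$, and $2rT<\ell$. Going back in time, we see that each edge of $M\setminus A_3$ is within distance $2rT$ of an edge of $D$ which is exposed in one of $X_0,\dots,X_{T-1}$. Each $X_i$ has law $\nu$, so \eqref{eq:few} gives $\mE|M|\leq\Theta$.

\medskip\noindent
\emph{Step 4: comparison of entropies and energies.}
From now on write $X,Y,Z$ for $X_T,Y_T,Z_T$. If the marks had the product law and were independent of $X_0$, then $Z$ would have law $\pi$ and be independent of $O$. By data processing and the chain rule,
\begin{equation}\label{eq:Z}
-H(Z_A\mid O,Z_{A^c})-\mE\log\pi(Z_A\mid Z_{A^c})\leq\calD\leq\Theta.
\end{equation}
We have $Y_A=Z_A$, and by \eqref{eq:meas} $Y_{A^c}$ is a function of $(O,Z_{A^c})$. Given $M$, the configurations $X$ and $Y$ determine each other edge by edge. Hence, by \eqref{eq:subset},
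\begin{equation}\label{eq:entropy}
\begin{split}
H(Z_A\mid O,Z_{A^c})&\leq H(Y_A\mid Y_{A^c})\leq H(X_A\mid X_{A^c})+H(M)\\
&\leq H(X_A\mid X_{A^c})+\Theta.
\end{split}
\end{equation}

To compare the energies, pass from $X$ to $Z$ in two stages. First replace $X$ by $Z$ outside $A_1$. By \eqref{eq:spec}, this changes $\log\pi(\omega_A\mid\omega_{A^c})$ by at most $2k_{A,A_1}(X)\log q$. Since $Z=Y$ on $A_1$, at most $|M|$ edges remain to be changed, and each costs at most $C$ by finite energy. Thus
\begin{equation}\label{eq:energy}
-\mE\log\pi(X_A\mid X_{A^c})\leq-\mE\log\pi(Z_A\mid Z_{A^c})+\Theta.
\end{equation}
As $X$ has law $\nu$, the claim follows from \eqref{eq:Gamma}, \eqref{eq:Z}, \eqref{eq:entropy} and \eqref{eq:energy}.
\end{proof}

\subsection{Local relaxation}

\begin{theorem}\label{teo:local}
There is an integer $b$ with the following property. Let $r\geq r_0$ with $r^b\leq n/10$, let $o$ be a site, let $s\geq r^b$, and let $F_1,\dots,F_s$ be sets of edges containing $B(o,r^b)$. Then, for every law $\nu$,
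$$
\Gamma_{B(o,1)}(\nu P_{F_1}\cdots P_{F_s})\leq e^{-r^a/2}.
$$
\end{theorem}

\begin{proof}
Take $K$ as in Proposition \ref{prp:main} and larger than the exponent in Lemma \ref{lem:count}. Set
$$
\delta=r^{-K},\qquad w=r^{3K},\qquad J=r^{K+2},\qquad b=4K+3.
$$
For $0\leq j\leq J$ let $B_j=B(o,(j+1)w)\subset B(o,r^b)$. Let $\Gamma_j(t)$ and $\Delta_j(t)$ be the free energy and the dissipation in $B_j$ of $\nu_t=\nu P_{F_1}\cdots P_{F_t}$.

Let $j<J$. By Lemmas \ref{lem:crossing} and \ref{lem:count}(ii),
\begin{align*}
3\log q\cdot\nu_{t+1}[k_{B_j,B_{j+1}}]&\leq\frac{Cr^K}{w}\big(\Delta_{j+1}(t+1)+|B_J|\varrho\big)\\
&\leq\frac\delta8\,\Gamma_{j+1}(t+1)+|B_J|\varrho .
\end{align*}
By Proposition \ref{prp:main}, $\Delta_{j+1}(t)\geq\delta\,\Gamma_j(t)-|B_J|\varrho$. Inserting both bounds in Proposition \ref{prp:balance} gives
\begin{equation}\label{eq:rec}
\Gamma_j(t+1)\leq\Gamma_{j+1}(t)-\delta\,\Gamma_j(t)+\frac\delta8\,\Gamma_{j+1}(t+1)+2|B_J|\varrho.
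\end{equation}

Let $z=(1+\delta/4)^{-1}$ and $\Phi_t=\sum_{j<J}z^j\Gamma_j(t)$. Since $z^{J-1}\leq\varrho$ and $\Gamma_J(t)\leq C|B_J|\leq r^C$, we have
$$
\sum_{j<J}z^j\Gamma_{j+1}(t)\leq(1+\delta/4)\Phi_t+r^C\varrho.
$$
Multiply \eqref{eq:rec} by $z^j$ and sum over $j<J$. We obtain
$$
(1-\delta/4)\,\Phi_{t+1}\leq(1-3\delta/4)\,\Phi_t+r^C\varrho,
$$
and so $\Phi_{t+1}\leq(1-\delta/2)\Phi_t+r^C\varrho$. As $\Phi_0\leq r^C$ and $s\delta\geq r^2$, it follows that $\Gamma_0(s)\leq\Phi_s\leq r^C\varrho\leq e^{-r^a/2}$.
\end{proof}

\section{The mixing time of the Swendsen--Wang dynamics}\label{sec:mixing}

Let $\mathsf d(t)=\max_\omega\|P^t(\omega,\cdot)-\pi\|$.

\begin{theorem}\label{teo:upper}
Let $d\geq2$, let $q\geq2$ be an integer, let $p_c<p<1$, and assume \eqref{SM}. There is $c>0$ such that $\mathsf d(t)\leq Ne^{-ct}$ for all large $n$ and all $t\geq0$. In particular the spectral gap of $P$ is at least $1-e^{-c}$.
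\end{theorem}

\begin{proof}
The map $\nu\mapsto\hat\nu$ is linear, so $\|\nu\|_e=\|\hat\nu-\hat\nu R_{\{e\}}\|$ is a seminorm on signed measures. Define
$$
\psi(t)=\max_{e\in E}\ \sup_\nu\|\nu P^t\|_e,
$$
where $\nu$ ranges over all laws. This function is nonincreasing. For two laws $\nu,\nu'$, the triangle inequality gives
\begin{equation}\label{eq:linear}
\|(\nu-\nu')P^t\|_e\leq2\|\nu-\nu'\|\,\psi(t).
\end{equation}
For Markov kernels $K_i$, telescoping gives $\|\nu-\nu K_1\cdots K_s\|\leq\sum_i\|\nu-\nu K_i\|$. We apply this to $R_F=\prod_{e\in F}R_{\{e\}}$ and then to the kernels $P_{F_i}$, and find
\begin{equation}\label{eq:telescope}
\|\nu-\nu P_{F_1}\cdots P_{F_s}\|\leq\sum_{i=1}^s\sum_{e\in F_i}\|\nu\|_e.
\end{equation}
Finally $\KL(\hat\nu\|\hat\nu R_{\{e\}})=\Delta_{\{e\}}(\nu)$. So if $o$ is an end of $e$, Pinsker's inequality gives $\|\nu\|_e^2\leq\Gamma_{B(o,1)}(\nu)$. By Theorem \ref{teo:local},
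\begin{equation}\label{eq:stretched}
\psi(t)\leq e^{-t^c}\qquad\text{for }C\leq t\leq n/10.
\end{equation}

We now improve this rate. Let $C\leq t\leq n^c$, and fix an edge $e$ with an end $o$. Set $r=\lceil(4t)^{1/a}\rceil$, $s=r^b$ and $F=B(o,s)$. Let $\nu$ be the law of the chain at time $t$, from any initial law, and let $\nu'=\nu P_F^s$. By \eqref{eq:telescope}, $\|\nu-\nu'\|\leq s|F|\psi(t)$. Theorem \ref{teo:local} applies to the whole product $P_F^sP^t$, and gives $\|\nu'P^t\|_e\leq e^{-r^a/4}\leq e^{-t}$. By \eqref{eq:linear},
$$
\|\nu P^t\|_e\leq 2s|F|\,\psi(t)^2+e^{-t}.
$$
Hence there is a constant $M$ such that
$$
\psi(2t)\leq t^M\psi(t)^2+e^{-t}.
$$
It follows that $x(t)=2^{M+1}t^M(\psi(t)+e^{-t/2})$ satisfies $x(2t)\leq x(t)^2$. By \eqref{eq:stretched}, there is a large constant $t_0$ with $x(t_0)\leq1/e$ for all large $n$. Iterating, and using that $\psi$ is nonincreasing, we get
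\begin{equation}\label{eq:exp}
\psi(t)\leq e^{-t/(2t_0)}\qquad\text{for }t_0\leq t\leq n^c.
\end{equation}

It remains to pass from $\psi$ to $\mathsf d$. Apply $r=\lfloor n/100\rfloor$ sweeps of the kernels $P_{\{e\}}$ to the law at time $t$. By \eqref{eq:telescope}, this moves the law by at most $r|E|\psi(t)$. By Lemma \ref{lem:settled}, the result is within $|E|e^{-\sqrt r}$ of $\pi$. Thus
$$
\mathsf d(t)\leq r|E|\psi(t)+|E|e^{-\sqrt r}.
$$
By \eqref{eq:exp}, $\mathsf d(t_1)\leq1/(2N)$ for some $t_1\leq C\log N$. Since $2\mathsf d$ is submultiplicative, $\mathsf d(t)\leq N^{-\lfloor t/t_1\rfloor}\leq Ne^{-ct}$ for all $t$. Every eigenvalue $\lambda\neq1$ of $P$ satisfies $|\lambda|^t\leq2\mathsf d(t)$, and letting $t\to\infty$ gives the bound on the gap.
\end{proof}

\begin{theorem}\label{teo:lower}
Under the same hypotheses, there is $c>0$ such that $\mathsf d(\lfloor c\log N\rfloor)\to1$ as $n\to\infty$.
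\end{theorem}

\begin{proof}
Choose $m=\lfloor\sqrt n/4\rfloor$ sites $x_i$, not on the boundary, at mutual distance at least $\sqrt n$. Let $e_i$ be an edge at $x_i$, and set $g_i=1_{\{e_i\in\omega\}}-\pi(e_i\in\omega)$. Let $1\leq t\leq\log N$, let $r=\lceil n^{1/4}\rceil$, and for $0\leq j\leq t$ let $B_{i,j}=B(x_i,1+8rj)$. These balls have radius $o(\sqrt n)$. By Lemmas \ref{lem:crossing} and \ref{lem:rare}, outside an event of $\pi$-probability at most $N\varrho$ we have $k_{B_{i,j},B_{i,j+1}}=0$ for all $i$ and all $j<t$.

Take such an $\omega$ and $i\neq i'$. Write $A,B,A',B'$ for $B_{i,j},B_{i,j+1},B_{i',j},B_{i',j+1}$. We have
$$
\calT_{A\cup A'}(\omega)\subset\calT_A(\omega\cap B)\times\calT_{A'}(\omega\cap B').
$$
In Lemma \ref{lem:rank} we now have $I=0$ for both annuli. So $\kappa(\omega)-\kappa(\omega\cup A)$ can be computed from $\omega\cap B$, and $\kappa(\omega\cup A)-\kappa(\omega\cup A\cup A')$ can be computed from $\omega\cap B'$. By \eqref{eq:group} the two groups have the same order, and so they are equal. Consequently, if $h$ and $h'$ depend only on $A$ and $A'$ respectively, then
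$$
Ph(\omega)=Ph(\omega\cap B),\qquad P(hh')(\omega)=Ph(\omega\cap B)\,Ph'(\omega\cap B').
$$
Iterate over $j$, using that $P$ is a contraction of $L^1(\pi)$. We obtain functions $h_i$, with $|h_i|\leq1$ and depending only on $B_{i,t}$, such that
\begin{equation}\label{eq:factor}
\pi\big[|P^tg_i-h_i|\big]\leq2tN\varrho,\qquad\pi\big[|P^t(g_ig_{i'})-h_ih_{i'}|\big]\leq2tN\varrho.
\end{equation}

Consider the statistic $U=\sum_ig_i(\omega)g_i(\omega')$. If $\omega$ and $\omega'$ are independent with law $\pi$, then $U$ has mean zero and, by \eqref{eq:mix}, variance at most $2m$.

Suppose instead that $\omega$ and $\omega'$ are the states of the stationary chain at times $0$ and $t$. By \eqref{eq:factor}, two distinct summands have covariance $\Cov_\pi(g_ih_i,g_{i'}h_{i'})+O(tN\varrho)$. So by \eqref{eq:mix} the variance is again at most $2m$. The quantity $\pi[g_iPg_i]$ is $p^2$ times the variance of the indicator that $e_i$ is monochromatic. By finite energy it is at least a constant $c_0\in(0,1)$. Since $P$ is positive semidefinite and $\pi[g_i^2]\leq1$, Jensen's inequality for the spectral measure gives $\pi[g_iP^tg_i]\geq c_0^t$. So $U$ has mean at least $mc_0^t$.

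If $t=\lfloor c\log N\rfloor$ with $c$ small, this mean is at least $m^{3/4}$. By Chebyshev's inequality, the distance between the two laws of $(\omega,\omega')$ tends to one. This distance is $\sum_\omega\pi(\omega)\|P^t(\omega,\cdot)-\pi\|\leq\mathsf d(t)$.
\end{proof}

\section{Applications to the Ising and Potts models in the ordered phase}\label{sec:appl}

We return to the chain on colorings, with $p=1-e^{-\beta}$. Its mixing time $t_{\rm mix}$ is the first time at which the total variation distance from the Potts measure is at most $1/4$ for every initial coloring. With a monochromatic boundary condition the boundary sites have a fixed color, and the clusters which touch them keep that color. The corresponding graph is the wired box.

\begin{corollary}\label{cor:potts}
In each of the following cases, the Swendsen--Wang dynamics on $N=n^d$ sites has $t_{\rm mix}=\Theta(\log N)$ and a spectral gap bounded away from zero uniformly in $n$.
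\begin{enumerate}[\indent (i)]
\item $d=2$, $q\geq2$ and $\beta>\beta_c=\log(1+\sqrt q)$, with periodic, free or monochromatic boundary condition.
\item $d\geq3$, $q=2$ and $\beta>\beta_c$, with periodic boundary condition.
\item $d\geq3$, $q\geq2$ and $\beta$ sufficiently large, with periodic, free or monochromatic boundary condition.
\end{enumerate}
The same holds at any other $\beta>\beta_c$ at which \eqref{SM} is satisfied.
\end{corollary}

\begin{proof}
The edge configurations produced by the chain on colorings evolve with kernel $P$. This is also true in the wired box, because fixing the color of one cluster does not change the law of $\tau_E$. Each of the two chains is obtained from the other by adding a half step at the beginning and at the end. So the worst case distance of either chain at time $t+1$ is at most that of the other at time $t$. By Theorems \ref{teo:upper} and \ref{teo:lower}, it remains to verify \eqref{SM}.

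For $d=2$ the value of $p_c$ was found in \cite{BD}. Blanca and Sinclair \cite[Section 4]{BS} proved \eqref{SM} for free and wired boxes, for all $q\geq1$ and $p<p_c$. Planar duality exchanges $p<p_c$ with $p>p_c$. It also exchanges free and wired boxes, apart from the loops, which are independent of all other edges. Since it preserves the midpoints of the edges, it preserves \eqref{SM}. The case of balls away from the boundary gives \eqref{SM} for the torus. This proves (i).

For the torus, \eqref{SM} is weak spatial mixing on $\mZ^d$. For $q=2$, $d\geq3$ and all $p>p_c$, this is due to Duminil-Copin, Goswami and Raoufi \cite{DGR}; see also \cite[Section 1.1]{GS}. This proves (ii).

For $p$ close enough to one, \eqref{SM} is proved in \cite{GS} for the torus and for free and wired boxes; see Sections 1.1 and 1.2 there. This proves (iii).
\end{proof}

Weak spatial mixing is conjectured to hold at every $p\neq p_c$ (see \cite{GS}). Under this conjecture, the corollary covers the whole ordered phase on the torus also for $q\geq3$ and $d\geq3$.

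\end{document}
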